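\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{prb}[pro]{Problem}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\p}{\partial}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Closed essential hypersurfaces]
{Closed essential hypersurfaces in cusped arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every non-compact arithmetic hyperbolic $n$-manifold, $n\geq 3$,
has a finite cover containing a closed, embedded, aspherical hypersurface whose
fundamental group injects with convex cocompact image. The limit sets of these
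hypersurfaces separate any two disjoint round balls at infinity. This extends the
closed quasi-Fuchsian surface theorem to arithmetic manifolds of all dimensions,
including the dimensions $n\geq 5$ in which they have no closed totally geodesic
hypersurfaces.

The proof rests on explicit linear relations among cohomology classes of congruence
covers, with control over their restrictions to the cusps.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic manifold $M=\HH^n/G$ is \textit{cusped} if it has finite volume and is
not compact. An \textit{essential hypersurface} in $M$ is an immersion of a closed
aspherical $(n-1)$-manifold which is injective on fundamental groups. The
hypersurface is \textit{convex cocompact} if its group $H<G$ acts cocompactly on the
convex hull of its limit set. In that case $H$ is word-hyperbolic and contains no
parabolic elements. When $n=3$, these are the closed quasi-Fuchsian surfaces.

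The cross-section of a cusp is always essential, but it is never convex cocompact.
We are concerned with the following problem.

\begin{prb}\label{prb}
Does every cusped hyperbolic $n$-manifold contain a convex cocompact essential
hypersurface?
\end{prb}

For $n=3$ the answer is yes. Cooper, Long and Reid \cite{CLR} constructed closed
essential surfaces which are not peripheral, but which carry parabolics.
Quasi-Fuchsian surfaces were found by Masters and Zhang \cite{MZ1}, \cite{MZ2}, and
then by Baker and Cooper \cite{BC}. Cooper and Futer \cite{CF} and Kahn and Wright
\cite{KW} showed that they are ubiquitous.

In higher dimensions the natural test cases are the arithmetic manifolds. A cusped
arithmetic manifold contains many totally geodesic hypersurfaces of finite volume
(see \cite{Mi}, \cite{BHW}), and for $n\leq 4$ some of these are closed. For
$n\geq 5$ none of them is closed, because an indefinite rational quadratic form in
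five or more variables represents zero. This is also the point at which the recent
construction of nearly geodesic hypersurfaces by Han and Jiang \cite{HJ} ceases to
apply to cusped arithmetic manifolds. To our knowledge, Problem \ref{prb} was open
for every arithmetic manifold of dimension at least five. We solve it for all
arithmetic manifolds.

\begin{thm}\label{main}
Let $M=\HH^n/G$ be a cusped arithmetic hyperbolic manifold, with $n\geq 3$, and let
$D^+$ and $D^-$ be disjoint closed round balls in $\p\HH^n$. Then some finite cover
of $M$ contains a closed, orientable, embedded hypersurface $\Sigma$ such that:

a. $\Sigma$ is aspherical, and $\pi_1\Sigma$ maps isomorphically to a subgroup $H$
of $G$;

b. $H$ is convex cocompact;

c. for a suitable choice of $H$ in its conjugacy class, the limit set of $H$
separates $D^+$ from $D^-$.
\end{thm}

Part c is ubiquity in the sense of \cite{CF}. Since every lattice has a torsion-free
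subgroup of finite index, we obtain:

\begin{cor}
For every $n\geq 3$, the group $O(n,1;\Z)$ has a convex cocompact subgroup which is
the fundamental group of a closed aspherical $(n-1)$-manifold. The same holds for
every non-uniform arithmetic lattice in $\mathrm{Isom}(\HH^n)$.
\end{cor}

If the cusps of $M$ have torus cross-sections, a \textit{Dehn filling} of $M$ is
formed by truncating the cusps and attaching a copy of $D^2\times T^{n-2}$ to each
boundary torus. It is \textit{long} if all of the attaching meridians are long.

\begin{cor}\label{fill}
Suppose that the cusps of $M$ have torus cross-sections. Then $\Sigma$ remains
$\pi_1$-injective in every sufficiently long Dehn filling of $M$.
\end{cor}

\noindent
\textit{Remarks:}\\
1. The manifold $\Sigma$ has the largest possible dimension, since $G$ has
cohomological dimension $n-1$.\\
2. Our hypersurfaces are made of totally geodesic and horospherical pieces, meeting
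at definite angles. We do not show that they can be made nearly geodesic, or that
their limit sets are topological spheres. Problem \ref{prb} remains open for
non-arithmetic manifolds.\\

\noindent
\textit{IDEA OF PROOF}\\
Our use of covers with controlled boundary slopes echoes Masters' work on punctured torus bundles \cite{Ma}. He
passes to a cover with several boundary tori, and writes down a non-separating
surface there as a difference of two classes. The difference is arranged so that the
surface misses a prescribed torus and has known slopes on others. The cyclic covers
dual to the surface then supply closed surfaces, as in \cite{CL}. We also use
differences of explicit classes. Ours vanish on a prescribed totally geodesic
hypersurface, and are non-zero on the cusps through which it passes.

Suppose that we cut $\HH^n$ along a periodic family of hyperplanes, having enough
slopes to divide every horosphere into bounded cells. (In dimension three, enclosing
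a cusp by surfaces of different slopes is the method of \cite{MZ1} and \cite{BC}.)
After truncating one of the resulting chambers at its ideal vertices, we get a closed
hypersurface from each boundary component. There is no reason for this hypersurface
to be aspherical. For example, three nearby hyperplanes may bound a thin prism. In
dimension three one would compress the surface, but there is no such remedy in higher
dimensions.

The new step is to remove all such configurations in advance. Whenever some
hyperplanes have no common point, we find classes $\psi_i$, one for each hyperplane,
with $\sum\psi_i=0$. In the associated cyclic covers, the lifts of the $i$th
hyperplane are indexed by the values of $\psi_i$. We keep only the lifts with index
$a_i$, where $\sum a_i\neq 0$. This destroys the configuration, and yet no cusp loses
any of its slopes.\\

\noindent
\textit{A QUESTION}\\
Our method separates hyperplanes which have no common point, but it gives no control
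over the angles between those which do meet.\\

\noindent
\textbf{Question:} Can the hypersurface in Theorem \ref{main} be chosen with all
principal curvatures arbitrarily close to zero?\\

\noindent
\textit{PLAN OF PAPER}\\
Notation is set up in Section 2. The linear relations are constructed in Section 3,
and are used in Section 4 to select a family of hyperplanes. Section 5 describes the
complement of a truncated chamber. Theorem \ref{main} and Corollary \ref{fill} are
proved in Section 6, and Section 7 contains an example of a relation.

\section{Conventions}

Let $\Lambda=\Z^{n+1}$, with an integral symmetric bilinear form $x\cdot y$ of
signature $(n,1)$ which represents zero. We identify $\HH^n$ with one sheet of
$\{y\in\Lambda\otimes\mathbb{R} : y\cdot y=-1\}$, and let $\G$ be the group of
automorphisms of the form on $\Lambda$ which preserve this sheet. Every non-uniform
arithmetic lattice in $\mathrm{Isom}(\HH^n)$ is, after conjugation, commensurable
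with such a group (see \cite{LM}). For $q\geq 3$, the principal congruence subgroup
$\G(q)$ is normal and torsion-free, and it preserves orientation.

A vector $u$ is \textit{positive} if $u\cdot u>0$. We then write
$|u|=\sqrt{u\cdot u}$, and let $u^\perp$ be the hyperplane
$\{y\in\HH^n : y\cdot u=0\}$. If $u$ is not positive, then the sign of $y\cdot u$ is
constant on $\HH^n$. Finitely many hyperplanes have a common point in $\HH^n$ if and
only if their normals span a positive definite subspace. A hyperplane is
\textit{rational} if it has a normal in $\Lambda$. For $k>0$, the $\G$-invariant
family
$$\cW_k=\{u^\perp : u\in\Lambda,\ 0<u\cdot u\leq k\}$$
is locally finite.

A \textit{cusp} is a point $p\in\p\HH^n$ represented by a primitive null vector
$v_p\in\Lambda$. There are finitely many $\G$-orbits of cusps. The hyperplane
$u^\perp$ \textit{passes through} $p$ if $u\cdot v_p=0$. In the upper half-space
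model with $p=\infty$, such a hyperplane is vertical, and we call its direction its
\textit{slope} at $p$. The stabilizer $P_p$ of $p$ in $\G(q)$ fixes $v_p$, and acts
on each horosphere about $p$ as a lattice of translations.

Given $\epsilon>0$, let $B_p=\{y\in\HH^n : |y\cdot v_p|<\epsilon\}$, an open
horoball, and let
$$X=\HH^n-\bigcup_p B_p.$$
The quotient $X/\G$ is compact. Because the products $v_p\cdot v_{p'}$ and
$u\cdot v_p$ are integers, the following hold for fixed $k$ and all small $\epsilon$:

\medskip
\noindent
(H1) distinct horoballs $B_p$ are more than $30$ apart;\\
(H2) a hyperplane of $\cW_k$ which comes within $30$ of $B_p$ passes through $p$.

\medskip
\noindent
By decreasing $\epsilon$, we may also arrange that the interior of $X$ contains any
given compact set.

\section{Cohomology and boundary slopes of congruence covers}

We begin with the classes dual to totally geodesic hypersurfaces. The use of
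congruences to control the intersections of such hypersurfaces is due to Millson
\cite{Mi}, and the cycles below are of the kind studied by Kudla and Millson
\cite{KM}.

For $e\in\Lambda$ and $q\geq 3$, let
$$Z_q(e)=\{x\in e+q\Lambda : x\cdot x=e\cdot e\}.$$
This set is $\G(q)$-invariant. For $y,y'\in\HH^n$, put
$$c_e(y,y')=\frac12\sum_{x\in Z_q(e)}\big(\sgn(x\cdot y')-\sgn(x\cdot y)\big),$$
where $\sgn 0=0$. A term can be non-zero only if $x$ is positive and $x^\perp$ meets
the segment $[y,y']$, so the sum is finite. The function $c_e$ is
$\G(q)$-invariant, and $c_e(y,y')+c_e(y',y'')=c_e(y,y'')$. It follows that
$$\phi_e(g)=c_e(y,gy)$$
does not depend on $y$, and is a homomorphism on $\G(q)$. Taking $y$ generic, we see
that its values are integers. If $e$ is not positive, then $\phi_e=0$.

\begin{lem}\label{slide}
Let $e,u\in\Lambda$, with $u$ positive, and let $e'=e+mu$ for some $m\in\Z$. Then,
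for all large $q$, the difference $\phi_{e'}-\phi_e$ vanishes on the stabilizer of
$u^\perp$ in $\G(q)$.
\end{lem}

\begin{proof}
It is enough to show that $c_e(y,y')=c_{e'}(y,y')$ when $y,y'\in u^\perp$. Suppose
that $x\in Z_q(e)$ contributes to $c_e(y,y')$. Then $e$ is positive, and $x^\perp$
meets $u^\perp$. So $x$ and $u$ span a positive definite subspace, and
$|x\cdot u|\leq |e||u|$. We also have $x\cdot u\equiv e\cdot u \pmod q$. If
$q>|e||u|+|e\cdot u|$, this forces $x\cdot u=e\cdot u$.

Thus, for large $q$, the sum defining $c_e(y,y')$ may be restricted to
$$Z_q^u(e)=\{x\in Z_q(e) : x\cdot u=e\cdot u\},$$
and similarly for $e'$. The map $x\mapsto x+mu$ is a bijection from $Z_q^u(e)$ to
$Z_q^u(e')$, and it changes neither $x\cdot y$ nor $x\cdot y'$. So the two sums agree
term by term.
\end{proof}

Let $W$ be a rational hyperplane. We say that a homomorphism $\psi:\G(q)\to\Z$ is
\textit{adapted} to $W$ if it vanishes on the stabilizer of $W$, and is non-zero on
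$P_p$ for every cusp $p$ through which $W$ passes.

\begin{lem}\label{adapted}
If $u\in\Lambda$ is positive, then $\phi_u$ is adapted to $u^\perp$ for all large
$q$.
\end{lem}

\begin{proof}
Lemma \ref{slide}, with $e=0$, shows that $\phi_u$ vanishes on the stabilizer of
$W=u^\perp$.

Assume that $q>2u\cdot u$, and let $W$ pass through $p$. Suppose that $x\in Z_q(u)$
and $x\cdot v_p=0$. The form is positive semi-definite on the orthogonal complement
of $v_p$, so $|x\cdot u|\leq u\cdot u$. Since $x\cdot u\equiv u\cdot u\pmod q$, we
get $x\cdot u=u\cdot u$. Hence $x-u$ is null and orthogonal to $v_p$, and so it is a
multiple of $v_p$.

Choose $g\in P_p$ with $gW\neq W$. Choose $y\in W$ in a horoball about $p$ which is
so small that every hyperplane $x^\perp$ meeting it, with $x\in Z_q(u)$, passes
through $p$. This horoball also contains $gy$. Therefore only vectors $x=u+sv_p$
contribute to $c_u(y,gy)$. For each of them, $x\cdot gy-x\cdot y=u\cdot gy$, so no
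two terms have opposite signs. Finally, $u\cdot gy\neq 0$, because $gW$ is parallel
to $W$ and distinct from it. Thus the term $x=u$ is non-zero, and
$\phi_u(g)\neq 0$.
\end{proof}

An \textit{obstruction} is a finite set of rational hyperplanes which has no common
point in $\HH^n$, although each of its proper subsets has one. An obstruction has at
least two members.

\begin{pro}\label{relation}
Let $\{W_1,\dots,W_j\}$ be an obstruction. Then, for all large $q$, there are
homomorphisms $\psi_1,\dots,\psi_j:\G(q)\to\Z$ such that $\psi_i$ is adapted to
$W_i$, and
$$\psi_1+\dots+\psi_j=0.$$
\end{pro}

\begin{proof}
Write $W_i=u_i^\perp$, with $u_i\in\Lambda$. The span of the $u_i$ is a rational
subspace which is not positive definite. So there is a non-zero vector
$$w=m_1u_1+\dots+m_ju_j,\qquad m_i\in\Z,\qquad w\cdot w\leq 0.$$
Every proper subset of the $u_i$ spans a positive definite subspace, so each $m_i$ is
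non-zero.

Let $\mathcal R$ be the group of all $j$-tuples $(\psi_1,\dots,\psi_j)$ of
homomorphisms $\G(q)\to\Z$ which sum to zero, and in which $\psi_i$ vanishes on the
stabilizer of $W_i$ for each $i$. This is a finitely generated free abelian group.

Put $e_0=0$ and $e_i=m_1u_1+\dots+m_iu_i$, and define
$$\psi_i=\phi_{e_i}-\phi_{e_{i-1}}.$$
Since $e_0=0$ and $e_j=w$ are not positive, the sum of the $\psi_i$ is
$\phi_w-\phi_0=0$. By Lemma \ref{slide}, this tuple lies in $\mathcal R$ when $q$ is
large. Its first entry is $\phi_{m_1u_1}$, which is adapted to $W_1$ by Lemma
\ref{adapted}. We may repeat the construction with any one of the hyperplanes listed
first. So, for large $q$ and each $i$, some element of $\mathcal R$ has its $i$th
entry adapted to $W_i$.

Now suppose that $W_i$ passes through $p$. The tuples whose $i$th entry vanishes on
$P_p$ form a proper subgroup of $\mathcal R$ with torsion-free quotient, and hence a
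subgroup of infinite index. This subgroup depends only on $i$ and the $\G(q)$-orbit
of $p$, so there are finitely many such subgroups. They cannot cover $\mathcal R$,
and any tuple outside their union is as required.
\end{proof}

\section{Selecting hyperplanes in cyclic covers}

Fix $k$ and $\epsilon$, and write $\cW=\cW_k$. By a \textit{test ball} we mean a
closed ball of radius $14$ whose center lies in $X$.

\begin{pro}\label{select}
Let $W_0\in\cW$, and let $\cF$ be a finite subset of $\cW-\{W_0\}$. Then there are an
integer $q\geq 3$, a finite-index subgroup $\G'<\G(q)$, and a $\G'$-invariant subset
$\cS\subset\cW$, such that:

a. the hyperplanes of $\cS$ which meet any one test ball have a common point in
$\HH^n$;

b. if $W\in\cW$ passes through a cusp $p$, then $hW\in\cS$ for some $h\in P_p$;

c. $W_0\in\cS$, and $\cS\cap\cF=\emptyset$.
\end{pro}

\begin{proof}
Call an obstruction in $\cW$ \textit{small} if all of its members meet a single test
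ball. Since $X/\G$ is compact and $\cW$ is locally finite, there are finitely many
$\G$-orbits of small obstructions. Choose $q$ so large that:
\begin{enumerate}
\item Proposition \ref{relation} applies to every small obstruction, and Lemma
\ref{adapted} gives a class adapted to each member of $\cF$;
\item no two members of the same small obstruction lie in the same $\G(q)$-orbit;
\item no member of $\cF$ lies in the $\G(q)$-orbit of $W_0$.
\end{enumerate}
As $\G(q)$ is normal in $\G$, it suffices to arrange (1) and (2) for one obstruction
in each $\G$-orbit. Conditions (2) and (3) hold for large $q$, because the primitive
normals of two hyperplanes in the same $\G(q)$-orbit are congruent modulo $q$, up to
sign.

Let $\mathcal T$ be the finite set consisting of one small obstruction from each
$\G(q)$-orbit, together with the singletons $\{W\}$ for $W\in\cF$. For
$\tau=\{W_1^\tau,\dots,W_j^\tau\}\in\mathcal T$, choose classes $\psi_i^\tau$ adapted
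to $W_i^\tau$. When $\tau$ is an obstruction, we choose them with sum zero.

Next choose pairwise distinct primes $L_\tau$, such that $\psi_i^\tau$ is non-zero
modulo $L_\tau$ on $P_p$ whenever $W_i^\tau$ passes through $p$. This is possible
since $\psi_i^\tau(P_p)$ depends only on the $\G(q)$-orbit of $p$.

Finally, choose residues $a_i^\tau\in\Z/L_\tau$ with $\sum_i a_i^\tau\neq 0$, subject
to one restriction: if $W_0=gW_i^\tau$ for some $g\in\G(q)$, then
$a_i^\tau=\psi_i^\tau(g)$. By (3), the restriction does not affect singletons. By
(2), it affects at most one member of an obstruction, and so another residue remains
free.

We define $\cS$ to be the set of $W\in\cW$ which satisfy
\begin{equation}\label{test}
\psi_i^\tau(g)\equiv a_i^\tau \pmod{L_\tau}
\quad\text{whenever } W=gW_i^\tau,\ g\in\G(q).
\end{equation}
For given $W$, $\tau$ and $i$, the value $\psi_i^\tau(g)$ is independent of the
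choice of $g$, because $\psi_i^\tau$ vanishes on the stabilizer of $W_i^\tau$. Let
$\G'$ be the intersection of the kernels of the maps $\psi_i^\tau$ modulo $L_\tau$.
It has finite index, and it preserves $\cS$.

If part a failed, then $\cS$ would contain a small obstruction. This has the form
$g\tau$, with $\tau\in\mathcal T$ and $g\in\G(q)$. Summing (\ref{test}) over its
members gives
$$0=\sum_i\psi_i^\tau(g)\equiv\sum_i a_i^\tau\pmod{L_\tau},$$
which is a contradiction.

For part b, let $W$ pass through $p$. Each $\tau$ has at most one member in the
$\G(q)$-orbit of $W$. If it has one, say $W=gW_i^\tau$, then the condition which
$\tau$ imposes on $hW$, for $h\in P_p$, is
$$\psi_i^\tau(h)\equiv a_i^\tau-\psi_i^\tau(g)\pmod{L_\tau}.$$
The hyperplane $W_i^\tau$ passes through $g^{-1}p$, and $P_p=gP_{g^{-1}p}g^{-1}$. So
$\psi_i^\tau$ maps $P_p$ onto $\Z/L_\tau$. The primes are distinct, and therefore
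these congruences have a simultaneous solution $h\in P_p$.

For part c, $W_0$ satisfies (\ref{test}) by the choice of residues. If $W\in\cF$,
then $W$ fails (\ref{test}) for $\tau=\{W\}$ and $g=1$.
\end{proof}

\section{The complement of a chamber}

In this section we assume that (H1) and (H2) hold, and that $\cS\subset\cW$ satisfies
part a of Proposition \ref{select}. Let $U$ be a \textit{chamber} of $\cS$, that is,
the closure of a component of $\HH^n-\bigcup\cS$. Let $N=U\cap X$, and let $o$ be an
interior point of $N$.

A \textit{piece} is either one of the horoballs $B_p$, or an open half-space which is
bounded by a hyperplane of $\cS$ and does not contain $o$. The pieces are open and
convex, they do not depend on $o$, and their union is $\HH^n-N$. For a piece $K$, let
$t(K)=d(o,K)>0$, and let the \textit{foot} $x_K$ be the point of $\overline K$
nearest to $o$. Only finitely many pieces meet any ball. We list the pieces in order
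of non-decreasing $t$, breaking ties arbitrarily, and study the effect of attaching
them one at a time. This is a familiar device from combinatorial Morse theory
(compare \cite{BB}).

\begin{lem}\label{feet}
Let $K$ and $K'$ be closed convex sets with a common point. Let $x$ and $x'$ be their
nearest points to $o$, and suppose that $t=d(o,x)\geq t'=d(o,x')$. Then
$d(x,K')\leq 4$, and $d(x,x')\leq 4+t-t'$.
\end{lem}

\begin{proof}
Let $y\in K\cap K'$, and let $z$ and $z'$ be the points of $[o,y]$ at distances $t$
and $t'$ from $o$. Unless $x$ is $o$ or $y$, the angle at $x$ between $o$ and $y$ is
at least $\pi/2$. So $x$ is within $\log(1+\sqrt2)<1$ of $[o,y]$, and hence
$d(x,z)\leq 2$. Likewise $d(x',z')\leq 2$, and this gives the second inequality. Both
ends of $[z',y]$ are within $2$ of the convex set $K'$, so $d(z,K')\leq 2$. This gives
the first.
\end{proof}

\begin{lem}\label{common}
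Let $A_1,\dots,A_r$ be half-space pieces whose boundaries all meet one test ball.
Then $A_1\cap\dots\cap A_r\neq\emptyset$.
\end{lem}

\begin{proof}
The hyperplanes $\p A_i$ have a common point $y$, and none of them contains $o$. The
ray from $o$ through $y$ enters every $A_i$ as it passes $y$.
\end{proof}

\begin{lem}\label{attach}
Let $K$ be a piece, and let $K^-$ be the union of the earlier pieces. Then
$K\cap K^-$ is empty or contractible.
\end{lem}

\begin{proof}
We may assume that some earlier piece meets $K$, and that no earlier piece contains
$K$. Let $A_1,\dots,A_r$ be the earlier half-spaces which meet $K$.

\medskip
\noindent
\textit{Case a: $K=B_p$.}
No other horoball meets $K$. Each $\p A_i$ meets $B_p$, so it passes through $p$, by
(H2). By Lemma \ref{feet}, it comes within $4$ of the point $x_K\in X$. By Lemma
\ref{common}, the $A_i$ have a common point. In the upper half-space model with
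$p=\infty$, the $A_i$ are vertical, so they share a vertical line, and hence a point
of $B_p$. Thus $K\cap K^-$ is a union of convex sets with a common point, and is
contractible.

\medskip
\noindent
\textit{Case b: $K$ is a half-space.}
We first observe that each $\p A_i$ meets $\p K$. Otherwise, since $A_i$ and $K$ meet
and both miss $o$, one of them would contain the closure of the other. We have
excluded $K\subset A_i$, and $\overline{A_i}\subset K$ would give $t(A_i)>t(K)$.
Applying Lemma \ref{feet} to the two hyperplanes, we get $d(x_K,\p A_i)\leq 4$.

Suppose that no earlier horoball meets $K$. Then $x_K\in X$, since a horoball
containing $x_K$ would meet $K$ and be closer to $o$. By Lemma \ref{common}, the sets
$K,A_1,\dots,A_r$ have a common point, and again $K\cap K^-$ is contractible.

Suppose instead that an earlier horoball $B_p$ meets $K$. Since $t(B_p)\leq t(K)$,
the closure of $B_p$ is not contained in $K$, and so it meets $\p K$. Lemma
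\ref{feet} gives $d(x_K,B_p)\leq 4$. By (H1), $B_p$ is the only earlier horoball
which meets $K$. By (H2), the hyperplanes $\p K$ and $\p A_i$ all pass through $p$.
Put $p$ at $\infty$, so that $B_p$ consists of the points of height greater than some
$h$. Upward translation by $s$, for $0\leq s\leq h$, is a homotopy of
$$K\cap K^-=K\cap(B_p\cup A_1\cup\dots\cup A_r)$$
within itself. It ends in the convex subset $K\cap B_p$. So $K\cap K^-$ is
contractible.
\end{proof}

\begin{cor}\label{contr}
Each component $C$ of $\HH^n-N$ is contractible. Every piece in $C$, other than the
first, meets an earlier piece.
\end{cor}

\begin{proof}
By Lemma \ref{attach}, each piece either starts a new component of the union of the
pieces listed so far, or is attached to a single existing component along a
contractible set. By induction, the components are contractible at every stage, and
two of them never merge. So only one piece of $C$ starts a new component. Also $C$ is
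an increasing union of contractible open sets, so it is weakly contractible, and
therefore contractible.
\end{proof}

We next estimate the size of a component, as seen from $o$. All angles are measured
at $o$. A convex set at distance $t>0$ lies in a half-space at distance $t$, which
lies in a cone of half-angle $\theta$, where $\sin\theta=1/\cosh t$. So its angular
diameter is at most $2\pi e^{-t}$.

\begin{lem}\label{angle}
Let $C$ be a component of $\HH^n-N$, with first piece $K_*$. Suppose that
$t(K)\geq s$ for all other pieces $K$ in $C$. Then every point of $C$ is within angle
$30e^{-s}$ of $K_*$. In particular, the angular diameter of $C$ is at most
$67e^{-d(o,C)}$.
\end{lem}

\begin{proof}
Let $K_0$ be a piece in $C$. If $K_i\neq K_*$, let $K_{i+1}$ be the earliest piece
which meets $K_i$. By Corollary \ref{contr}, $K_{i+1}$ comes before $K_i$, and the
sequence ends at some $K_m=K_*$. Note that $K_{i+2}$ is disjoint from $K_i$, since it
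comes before $K_{i+1}$.

\medskip
\noindent
\textit{Claim:} If $i+3\leq m$, then $t(K_{i+3})\leq t(K_i)-1$.

\medskip
\noindent
\textit{Proof of claim:}
Suppose not, and let $x$ be the foot of $K_i$. By Lemma \ref{feet}, the feet of
$K_i,\dots,K_{i+3}$ all lie within $13$ of $x$.

We check that $d(x,X)\leq 1$. If $x$ lies in a horoball $B_p$, then $B_p$ meets
$K_i$, so $t(B_p)\geq t(K_{i+1})>t(K_i)-1$. Hence $[o,x]$ crosses $\p B_p$ within
distance $1$ of $x$.

Thus the four feet lie in one test ball. By Lemma \ref{common}, any two half-spaces
among the four pieces meet. By (H1), at most one of the four pieces is a horoball.
But $K_i\cap K_{i+2}$ and $K_{i+1}\cap K_{i+3}$ are both empty, which requires two
horoballs. The claim follows.

\medskip
Consecutive pieces in the sequence meet. So the angle from any point of $K_0$ to
$K_*$ is at most
$$\sum_{i=0}^{m-1}2\pi e^{-t(K_i)}\leq \frac{6\pi e^{-s}}{1-e^{-1}}<30e^{-s}.$$
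For the last assertion, take $s=t(K_*)=d(o,C)$, and add the angular diameter of
$K_*$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof} (Of Theorem \ref{main})
We may assume that $G$ is commensurable with $\G$.

\medskip
\noindent
\textit{Step 1: the choices.}
Rational hyperplanes are dense, so there is a rational hyperplane $W_0$ whose sphere
at infinity is disjoint from $D^+\cup D^-$ and separates the two balls. Let $A_0$ be
the open half-space bounded by $W_0$ on the side of $D^+$, and choose
$o\notin\overline{A_0}$. As seen from $o$, the angle $\theta$ between $A_0$ and $D^-$
is positive. Choose $T>d(o,W_0)$ with $30e^{-T}<\theta$.

Choose $k$ so that $\cW=\cW_k$ contains $W_0$, and so that at each cusp $\cW$ contains
$n-1$ hyperplanes whose slopes have linearly independent normals. This is possible
because there are finitely many orbits of cusps. Choose $\epsilon$ so that (H1) and
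(H2) hold, and so that the closed ball $B(o,T)$ lies in the interior of $X$. Let
$\cF$ be the set of hyperplanes of $\cW$, other than $W_0$, which meet $B(o,T)$.

Let $\cS$ and $\G'$ be given by Proposition \ref{select}. We replace $\G'$ by
$\G'\cap G$. Let $U$ be the chamber of $\cS$ containing $o$, and let $N=U\cap X$.
Then $o$ is an interior point of $N$, the half-space $A_0$ is the first piece, and
every other piece has $t\geq T$. Let $C$ be the component of $\HH^n-N$ containing
$A_0$, and let $Z=\p C$.

\medskip
\noindent
\textit{Step 2: $Z$ is a contractible manifold.}
Near any point of $\p N$, the set $N$ is a convex polyhedron with non-empty interior,
in suitable smooth coordinates. Away from the horospheres $\p B_p$ we use the Klein
model. Near $\p B_p$ we use the upper half-space model with $p=\infty$, where all
nearby hyperplanes of $\cS$ are vertical. So $N$ and $\overline C$ are manifolds with
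boundary, and $Z$ is a union of components of $\p N$. By Corollary \ref{contr},
$\overline C$ is contractible.

Move each point of $\HH^n$ along the geodesic to its nearest point in $U$. A point
outside $U$ stays outside $U$ until the end of this homotopy. So $\overline C$
deformation retracts to $\overline C\cap U$. Next, in each horoball $B_p$, move the
points of $U$ vertically down to $\p B_p$. These points stay in $U$, by (H2), and
they stay in $B_p$ until the end. So $\overline C\cap U$ deformation retracts to
$\overline C\cap N=Z$. Therefore $Z$ is contractible. In particular, it is a single
component of $\p N$.

\medskip
\noindent
\textit{Step 3: the hypersurface.}
Let $J$ be the stabilizer of $U$ in $\G'$, and let $H$ be the stabilizer of $Z$ in
$J$. The chambers form a locally finite, $\G'$-invariant family, and $X/\G'$ is
compact. Hence $N/J$ is compact. Since $\G'$ acts freely and preserves orientation,
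$N/J$ is an orientable manifold, and $\Sigma=Z/H$ is a component of its boundary. By
Step 2, $\Sigma$ is closed and aspherical, with fundamental group $H$.

Distinct chambers have disjoint interiors, so the interior of $N/J$ embeds in the
finite cover $\HH^n/\G'$ of $M$. We push $\Sigma$ into this interior along a collar,
and round its corners. This proves part a.

\medskip
\noindent
\textit{Step 4: convex cocompactness.}
Since $H$ acts cocompactly on $Z$, it suffices to show that every geodesic segment
$[x,y]$ with $x,y\in Z$ lies within a uniform distance of $Z$. The segment lies in
the convex set $U$. Let $z\in[x,y]-Z$.

Suppose first that $z\in N$. The results of Section 5 hold for any interior base
point of $N$, so we may apply Lemma \ref{angle} to base points tending to $z$. The
angle between $x$ and $y$ then tends to $\pi$. Thus $\pi\leq 67e^{-d(z,C)}$, and so
$d(z,Z)=d(z,C)<4$.

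Now suppose that $z$ lies in a horoball $B_p$. Then $z$ lies on a subsegment of
$[x,y]$ whose endpoints are in $U\cap\p B_p\subset N$. By part b of Proposition
\ref{select}, $\cS$ contains $n-1$ hyperplanes through $p$ with independent slopes.
It also contains their translates under the lattice $P_p\cap\G'$. These hyperplanes
cut the horosphere $\p B_p$ into cells of bounded diameter, and $U\cap\p B_p$ lies in
one cell. The bound is uniform in $p$, because there are finitely many $\G'$-orbits
of cusps. So $z$ is uniformly close to a point of $[x,y]\cap N$, and hence to $Z$.
This proves part b.

\medskip
\noindent
\textit{Step 5: the limit set.}
Let $E^+$ and $E^-$ be the accumulation sets of $C$ and of $\HH^n-C$ in $\p\HH^n$.
They are closed, and they cover the sphere. Any segment from $C$ to its complement
meets $Z$, so $E^+\cap E^-$ is the accumulation set of $Z$. Since $Z/H$ is compact,
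this is the limit set of $H$.

The ball $D^+$ is disjoint from $E^-$, because $A_0\subset C$. By Lemma \ref{angle},
all of $C$ is within angle $30e^{-T}<\theta$ of $A_0$. So $D^-$ is disjoint from
$E^+$. This proves part c.
\end{proof}

\begin{proof} (Of Corollary \ref{fill})
We use the following special case of \cite[Section 4]{AGM}. Let $G$ be a torsion-free
relatively hyperbolic group, and let $H$ be a relatively quasiconvex subgroup which
meets every conjugate of every peripheral subgroup trivially. Then there is a finite
set of non-trivial elements of $G$ such that $H$ injects into every Dehn filling
whose filling kernels avoid this set.

Our group $G$ is hyperbolic relative to its cusp subgroups, and $H$ satisfies these
hypotheses because it is convex cocompact. The cyclic groups generated by
sufficiently long meridians avoid any given finite set of non-trivial elements.
\end{proof}

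\section{Example}

We illustrate the relations of Section 3 for the form
$-x_0^2+x_1^2+\dots+x_n^2$, where $n\geq 5$. Let $b_0,\dots,b_n$ be the standard
basis, let $v=b_0+b_4$, and put
$$u_1=b_1-b_2,\qquad u_2=b_2-b_3,\qquad u_3=b_3-b_1+v.$$
Then $u_i\cdot u_i=2$, and $u_i\cdot u_l=-1$ for $i\neq l$. The sum $u_1+u_2+u_3$ is
the null vector $v$. So the hyperplanes $W_i=u_i^\perp$ form an obstruction. They
pass through the cusp represented by $v$, where they bound a prism over an
equilateral triangle.

For $q\geq 5$, the proof of Lemma \ref{slide} shows that the classes
$$\psi_1=\phi_{u_1},\qquad \psi_2=\phi_{u_1+u_2}-\phi_{u_1},\qquad
\psi_3=-\phi_{u_1+u_2}$$
vanish on the stabilizers of $W_1$, $W_2$ and $W_3$ respectively. Their sum is zero.
Suppose that we keep $gW_1$ only when $\psi_1(g)\equiv 1$ modulo a prime $L$, and
keep $gW_i$, for $i=2,3$, only when $\psi_i(g)\equiv 0$. Then no $\G(q)$-translate of
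the prism retains all three of its sides. In Proposition \ref{relation}, this
relation is combined with those coming from the other orderings of the $u_i$. For
large $L$, this ensures that each of the three orbits of hyperplanes keeps its slopes
at every cusp.

\end{document}
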